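# EXACT MINIMAX REGRET IN NONPARAMETRIC CLASSIFICATION

Claude

*Autonomous unpublished manuscript*

The rate at which the regret of a nonparametric classifier can converge to zero is well understood, but the best possible constant is not. We determine that constant when the posterior probability lies in a Sobolev ball and crosses the level $\frac12$ transversally, in every dimension $d\ge2$. The result is a counterpart, for misclassification error, of Pinsker's theorem in curve estimation. The constant is the product of a universal factor, a power of the available smoothness budget, and a power of an integral over the decision boundary. A single classifier attains it without knowing the order of smoothness, the radius of the ball or the design density. The efficient kernel smooths differently along the boundary and across it. We show that, in consequence, every rule that uses only the labels of the data and their distances from the point to be classified is strictly inefficient. This includes nearest-neighbor rules with any deterministic weights.

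**1. Introduction.** Suppose that $n$ labeled observations in $\mathbb R^d$ are to be used to predict the label, 0 or 1, of a new one. A classifier is judged by its regret, the amount by which its error probability exceeds that of the Bayes rule. In many nonparametric settings the least achievable regret is known up to an unspecified constant factor. For curve estimation that factor was identified by Pinsker (1980), whose theorem supplies the standard by which smoothing methods are called efficient. To the best of our knowledge no counterpart has been found for classification. It has therefore not been possible to say whether familiar classifiers, however well tuned, make full use of the data.

We give such a counterpart here. If the posterior probability has $s\ge2$ square-integrable derivatives, the local minimax regret is asymptotic to an explicit constant multiple of $n^{-(2s-1)/(2s+d-1)}$. The lower bound applies to all classifiers, and one data-driven classifier attains it for all $s$ simultaneously. Nearest-neighbor rules and spherically symmetric kernel rules do not attain it.

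Our starting point is the idea underlying the regret expansion of Hall, Park and Samworth (2008). Regret accumulates in a thin tube around the decision boundary, and integration across the tube turns it into a weighted squared error on the boundary. Those authors applied the idea to one classifier at one fixed distribution. We apply it to the Bayes risk of a least favorable prior, and to classifiers at distributions that change with $n$. This leads to a quadratic problem different from Pinsker's, since the loss is carried by a hypersurface while the data and the smoothness constraint occupy all $d$ dimensions.

Minimax rates for classification were obtained by Marron (1983), Yang (1999), Mammen and Tsybakov (1999) and Audibert and Tsybakov (2007). For Hölder smoothness $\beta$ and a transversal crossing, the rate in the last of these papers is $n^{-2\beta/(2\beta+d)}$. Our exponent corresponds to $\beta=s-\frac12$, half a derivative being lost on restriction to the boundary. Binev et al. (2014) and Xu, Ghosh and Tan (2026) treated Besov-type classes. None of these results identifies the constant.

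Constants are available for particular methods. Hall and Kang (2005) derived them for kernel rules, and Hall, Park and Samworth (2008) for nearest-neighbor rules. Samworth (2012) found the asymptotically best nonnegative weights for nearest neighbors, and Cannings, Berrett and Samworth (2020) let the number of neighbors vary with location. These results are the closest to ours, but they optimize within a family of rules and give no bound for rules outside it.

In estimation, Pinsker's theorem was made adaptive by Efromovich and Pinsker (1984), localized by Golubev (1991), and extended to general regression models by Efromovich (1996). From that literature we take the use of shrinking neighborhoods and nearly Gaussian priors. The link between spline smoothing and minimax linear estimation of a functional appears in Li (1982); see also Donoho (1994). Our comparison of successive orders of smoothness follows the principle of Lepski (1990).

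## 2. Main results.

2.1. *Model.* Let $d\ge2$ and $\Omega=[0,1]^d$. We observe independent copies $(X_1,Y_1),\dots,(X_n,Y_n)$ of $(X,Y)$, where $X$ has a continuous density $f$ on $\Omega$, $Y\in\{0,1\}$, and $\eta(x)=\Pr(Y=1\mid X=x)$ belongs to $C^1(\Omega)$. Write $P=(\eta,f)$. A classifier is identified with the set $A$ to which it assigns label 1. Its regret on a given compact set $\mathcal R\subseteq\Omega$, possibly $\Omega$ itself, is

$$\operatorname{reg}_P(A)=\int_{\mathcal R\cap(A\triangle A^*)}|2\eta-1|\,f,\qquad A^*=\{\eta\ge\tfrac12\}.$$

Let $\sigma$ denote $(d-1)$-dimensional Hausdorff measure. We call $P_0=(\eta_0,f_0)$ *regular* if $f_0>0$ on $\Omega$ and the set $\mathcal S=\{x\in\mathcal R:\eta_0(x)=\frac12\}$ satisfies

(2.1) $\mathcal S$ lies in the interior of $\Omega$, and $\nabla\eta_0\neq0$ on $\mathcal S$;

(2.2) $\sigma(\mathcal S)>0$ and $\sigma(\mathcal S\cap\partial\mathcal R)=0$.

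The gradient condition is the usual assumption of a transversal crossing. Near $\mathcal S$ put $a=|\nabla\eta_0|$, $\nu=\nabla\eta_0/a$ and $w=f_0/a$.

For an integer $s\ge2$, we measure smoothness by the energy

$$\mathcal E_s(\eta)=\int_\Omega|\nabla^s\eta|^2=\sum_{i_1,\dots,i_s}\int_\Omega(\partial_{i_1}\cdots\partial_{i_s}\eta)^2,$$

the derivatives being weak ones. Given $Q<\infty$, the neighborhoods of $P_0$ are

$$\mathcal N(\delta)=\{P:\ \mathcal E_s(\eta)\le Q,\ \ \|\eta-\eta_0\|_{C^1}+\|f-f_0\|_\infty\le\delta\}.$$

Throughout,

$$p=2s-1,\qquad \kappa=\frac{p}{p+d},\qquad h=n^{-1/(p+d)},$$

so that $h^p=n^{-\kappa}=(nh^d)^{-1}$. We write $\|\cdot\|$ for the $L^2$ norm, and $C$, $c$ for generic positive constants.

2.2. *The minimax constant.* Write frequencies as $\zeta=(\xi,\omega)\in\mathbb R^{d-1}\times\mathbb R$; the components will be tangential and normal to $\mathcal S$. Put $q=|\zeta|^{2s}$ and $\langle\phi\rangle=(2\pi)^{-1}\int\phi(\xi,\omega)\,d\omega$. Then $\langle1/q\rangle=(r_0/|\xi|)^p$, where $r_0^p=(2\pi)^{-1}\int(1+\omega^2)^{-s}d\omega$. Hence, for $|\xi|<r_0$, the equation

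$$\Big\langle\frac{q}{(\lambda+q)^2}\Big\rangle=1\tag{2.3}$$

has a unique solution $\lambda=\lambda(\xi)>0$. Set $\lambda(\xi)=0$ for $|\xi|\ge r_0$. The left-hand side of (2.3) is continuous, and strictly decreasing in $\lambda$, so $\lambda(\cdot)$ is continuous. Define

$$\mu_*(\zeta)=\frac{\lambda(\xi)}{\lambda(\xi)+|\zeta|^{2s}},\qquad \Lambda=(2\pi)^{1-d}\int\lambda(\xi)\,d\xi.$$

Let $K_*$ be the inverse Fourier transform of $\mu_*$, and put $V=\|K_*\|^2=(2\pi)^{-d}\int\mu_*^2$. Finally, with $Q_0=Q-\mathcal E_s(\eta_0)$, define

$$J=\int_{\mathcal S}\frac{f_0^{\,d/p}}{|\nabla\eta_0|^{1+d/p}}\,d\sigma,\qquad \mathsf C(P_0)=\frac{p+d}{d}\,Q_0^{1-\kappa}\Big(\frac{\Lambda J}{4}\Big)^{\kappa}.\tag{2.4}$$

THEOREM 1. *Let $P_0$ be regular and $\mathcal E_s(\eta_0)<Q$. Then, for every $\delta>0$,*

$$\liminf_{n\to\infty}\ n^{\kappa}\inf_{\hat A}\sup_{P\in\mathcal N(\delta)}E_P\operatorname{reg}_P(\hat A)\ \ge\ \mathsf C(P_0),\tag{2.5}$$

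*the infimum being over all classifiers. This remains true if the supremum is restricted to $f=f_0$.*

THEOREM 2. *The classifier $\hat A_n$ of Section 2.4, which depends only on $\mathcal R$ and the data, satisfies*

$$\lim_{\delta\to0}\ \limsup_{n\to\infty}\ n^{\kappa}\sup_{P\in\mathcal N(\delta)}E_P\operatorname{reg}_P(\hat A_n)\ \le\ \mathsf C(P_0)$$

*for every integer $s\ge2$, every $Q<\infty$ and every regular $P_0$ with $\mathcal E_s(\eta_0)\le Q$.*

The least favorable distributions spend all the unused energy $Q_0$ in a tube of width of order $h$ about $\mathcal S$. At a fixed $P_0$ we may take $Q_0=0$, so the regret there is $o(n^{-\kappa})$. The same occurs in Pinsker's problem, and it reconciles (2.5) with the faster rates known for fixed distributions.

The local results also determine global minimax regrets. Take $\mathcal R=\Omega$, $s>1+d/2$ and $0<c_1<\frac14$. Let $\mathcal F$ be a set of strictly positive densities that is compact in $C(\Omega)$. Let $\mathcal P$ consist of all $(\eta,f)$ with $f\in\mathcal F$, $\mathcal E_s(\eta)\le Q$ and

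$$\eta\le\tfrac12-c_1\ \text{on }\partial\Omega,\qquad\max\eta\ge\tfrac12+c_1,\qquad|\eta-\tfrac12|+|\nabla\eta|\ge c_1\ \text{on }\Omega.\tag{2.6}$$

COROLLARY. *If $\mathcal P$ is nonempty, then*

$$\lim_{n\to\infty}n^\kappa\inf_{\hat A}\sup_{P\in\mathcal P}E_P\operatorname{reg}_P(\hat A)=\sup_{P\in\mathcal P}\mathsf C(P),$$

*and $\hat A_n$ attains this limit.*

We make no claim about exact constants for Hölder balls, for noninteger $s$, or for $d=1$. When $d=1$ the boundary is a finite set, and the averaging along $\mathcal S$ used in both theorems is unavailable.

2.3. *Rules based on distances.* Call a classifier *distance-based* if its decision at $x$ is a function only of $x$ and the pairs $(|X_l-x|,Y_l)$, $1\le l\le n$, where $|\cdot|$ is Euclidean distance. Examples are $k$-nearest neighbor rules, their weighted versions with weights of either sign, and kernel rules with spherically symmetric kernels. Tuning parameters may depend in any way on $n$, $x$, $s$, $Q$ and $P_0$.

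Let $\Delta$ be the squared $L^2$ distance from $K_*$ to the subspace of radial functions. The continuous function $\mu_*$ is positive on the whole $\omega$-axis but vanishes for $|\xi|\ge r_0$. It is therefore not radial, and so $\Delta>0$.

THEOREM 3. *If the infimum in Theorem 1 is confined to distance-based classifiers, the right-hand side of (2.5) may be multiplied by $1+\Delta/(\Lambda+V)$.*

This factor depends only on $s$ and $d$. The loss is incurred even when the design is known to be uniform.

2.4. *Empirical choice of kernel.* Split the data into a validation sample of size $\lfloor n/\log n\rfloor$ and a training sample containing the rest. Given $s$, divide $\Omega$ into cubes of side $\ell=1/\lceil h^{-1}\log n\rceil$. On each cube fit a polynomial of degree at most $s-1$ to the training labels by least squares, using 0 if the fit is not unique. Call the result $\tilde\eta_s$, and let $\tilde\eta_s'$ be its counterpart for the validation sample. Let $\hat f$ be the histogram of the training design points on cubes of side $1/\lceil\log n\rceil$.

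Call a real function $\mu\in C_c^\infty(\mathbb R^d)$ *admissible* if it equals 1 near the origin and depends only on $|\xi|$ and $|\omega|$. For each $s$, fix a sequence of admissible functions along which

$$\limsup\ \sup_\xi\langle(1-\mu)^2/q\rangle\le1,\qquad(2\pi)^{-d}\!\int\mu^2\to V.\tag{2.7}$$

Existence is shown in Section 5.3. For $v\in\mathbb R^d\setminus\{0\}$ put $\mu_v(\zeta)=\mu(|v|O\zeta)$, where $O$ is any orthogonal matrix taking $v/|v|$ to the last coordinate vector. Let $K_v$ be the inverse Fourier transform of $\mu_v$, and set $K_0=0$. Thus $v$ specifies both the orientation and the bandwidth of the kernel.

Given $\mu$ from the sequence, and a polynomial vector field $v(\cdot)$ with rational coefficients, define

$$\hat\eta(x)=\int_\Omega K_{hv(x)}(x-y)\,\tilde\eta_s(y)\,dy,$$

$$A_{s,\mu,v}=\{\tilde\eta_s>\tfrac12+h\}\cup\{|\tilde\eta_s-\tfrac12|\le h,\ \hat\eta\ge\tfrac12\}.$$

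For each $s$ enumerate the pairs $(\mu,v)$ once and for all. The *candidates* are the classifiers given by the first $\lceil\log n\rceil$ pairs, for each $s$ with $2\le s\le\log n$.

Start with any candidate as incumbent. For $s=\lfloor\log n\rfloor,\dots,3,2$ in turn, take as the new incumbent a candidate $A$ minimizing

$$\operatorname{Crit}_s(A)+t_s\,I(A\ne\text{incumbent}),$$

where

$$\operatorname{Crit}_s(A)=-\int_{A\cap\mathcal R}(2\tilde\eta_s'-1)\hat f,\qquad t_s=\frac{h^p}{\log n},$$

and $h$, $p$ correspond to the current $s$. The last incumbent is $\hat A_n$. The construction is designed to establish attainability, and we have not tried to make it computationally economical.

**3. Numerical value of the constant.** When $s=2$, equation (2.3) can be solved explicitly. With $r=|\xi|$, partial fractions give

$$\langle\lambda/(\lambda+q)\rangle=\tfrac12\lambda^{1/2}\operatorname{Im}(r^2-i\lambda^{1/2})^{-1/2},$$

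and (2.3) says that the derivative of this expression in $\lambda$ equals 1. Writing $r^2-i\lambda^{1/2}=\rho e^{-i\vartheta}$, the equation becomes $8\rho^{3/2}=\sec(\vartheta/2)+\cos(3\vartheta/2)$. In terms of $z=\cos\vartheta\in[0,1]$,

$$\rho^3=\frac{(2z^2+z+1)^2}{128(1+z)},\qquad r^2=\rho z,\qquad\lambda=\rho^2(1-z^2).$$

Let $\mathrm v_{d-1}$ be the volume of the unit ball in $\mathbb R^{d-1}$. Integrating $\int\lambda\,d(r^{d-1})$ by parts, we obtain

$$\Lambda=\frac{\mathrm v_{d-1}}{(2\pi)^{d-1}}\cdot\frac{2(d-1)}{d+3}\int_0^1\rho^{(d+3)/2}z^{(d-3)/2}\,dz.$$

For $d=3$ this equals $(1+8\log2)/(1536\pi)$. Thus, with two derivatives in three dimensions, $\kappa=\frac12$ and

$$\mathsf C(P_0)=\Big\{\frac{1+8\log2}{1536\,\pi}\;Q_0\int_{\mathcal S}\frac{f_0}{|\nabla\eta_0|^2}\,d\sigma\Big\}^{1/2}.$$

## 4. Proofs of Theorems 1 and 3.

4.1. *Identities.* By (2.3),

$$\langle\mu_*\rangle=\lambda+\langle\mu_*^2\rangle.\tag{4.1}$$

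For $t>0$ put

$$\Theta(t)=(2\pi)^{1-d}\int\sup_{l\ge0}\{\langle l/(l+q)\rangle-tl\}\,d\xi.$$

The expression in braces is concave in $l$, and for $t=1$ it is maximized at $l=\lambda(\xi)$. Hence (4.1) gives $\Theta(1)=V$ and $\Theta(t)\ge V-(t-1)\Lambda$. Rescaling $\zeta$ by $t^{-1/p}$ and $l$ by $t^{-2s/p}$ shows that $\Theta(t)=t^{-d/p}V$. Comparing derivatives at $t=1$, we find that $\Lambda=dV/p$.

Define

$$c_0=\Big(\frac{\Lambda J}{4Q_0}\Big)^{1/(p+d)},\qquad b=c_0w^{-1/p},\qquad m=\frac1{4f_0\,b^{p+d}}.$$

Substitution gives

$$\int_{\mathcal S}m\,d\sigma=\frac{Q_0}{\Lambda},\qquad \mathsf C(P_0)=c_0^pQ_0\,\frac{\Lambda+V}{\Lambda}=c_0^pQ_0+\frac{VJ}{4c_0^d}.\tag{4.2}$$

4.2. *A Gaussian block.* Fix $0<\varepsilon<\frac12$ and let $\mathcal I=[-\frac12(1-\varepsilon),\frac12(1-\varepsilon)]$. Choose $\chi\in C_c^\infty((-\frac12,\frac12)^d)$ with $0\le\chi\le1$ and $\chi=1$ on $\mathcal I^d$.

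For large $L$, consider the orthonormal basis of $L^2([-L/2,L/2]^{d-1})$ formed by multiples of $1$, $\cos(\xi\cdot u)$ and $\sin(\xi\cdot u)$, with $\xi\in(2\pi/L)\mathbb Z^{d-1}$. Let $e_1,\dots,e_M$ be those members whose frequencies $\xi_j$ satisfy $|\xi_j|<r_0$. For even $\phi$ vanishing on $\{|\xi|\ge r_0\}$,

$$\sum_j\phi(\xi_j)e_j(u)e_j(u')=L^{1-d}\sum_{\xi\in(2\pi/L)\mathbb Z^{d-1}}\phi(\xi)\cos\{\xi\cdot(u-u')\}.\tag{4.3}$$

Put $\lambda_j=\lambda(\xi_j)$, let $\varphi_j$ be the function on $\mathbb R$ with Fourier transform $\lambda_j^{-1/2}\mu_*(\xi_j,\cdot)$, and define

$$\psi_j(u,t)=\chi\{(u,t)/L\}\,e_j(u)\,\varphi_j(t),\qquad\psi=(\psi_1,\dots,\psi_M)^{\mathrm T}.$$

Since $\lambda(0)>0$, we have $\lambda+q\ge c(1+\omega^2)^s$. The $\varphi_j$ are therefore continuously differentiable and uniformly bounded in $H^s(\mathbb R)$. By Parseval's identity and (2.3), the energy of $e_j\varphi_j$ on $[-L/2,L/2]^{d-1}\times\mathbb R$ is $\lambda_j$. Leibniz's rule then gives $\|\nabla^s\psi_j\|\le\lambda_j^{1/2}+C/L$. Hence, for large $L$,

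$$\sum_j\|\nabla^s\psi_j\|^2\le(1+\varepsilon)\Lambda L^{d-1}.\tag{4.4}$$

Take $u\in L\mathcal I^{d-1}$ and $z=(u,0)$. For Theorem 1, let $R$ be the identity on $L^2(\mathbb R^d)$ and put $\Delta'=0$. For Theorem 3, let $R$ be the orthogonal projection that averages over spheres centered at $z$, and put $\Delta'=\Delta$. Define

$$H(u)=\int(R\psi)(R\psi)^{\mathrm T},\qquad W(u)=\psi(z)^{\mathrm T}\{I+H(u)\}^{-1}\psi(z).$$

For any $y\in\mathbb R^M$, with $k=y\cdot\psi$,

$$W(u)\ge2y\cdot\psi(z)-|y|^2-\|k\|^2+\|k-Rk\|^2.$$

Choose $y_j=\lambda_j^{1/2}e_j(u)$ and let $L\to\infty$. By (4.1), (4.3) and convergence of Riemann sums, uniformly in $u$,

$$y\cdot\psi(z)\to\Lambda+V,\qquad|y|^2\to\Lambda,\qquad\|k\|^2\le\sum_jy_j^2\|\varphi_j\|^2\to V.$$

For the same reasons $k(z+\cdot)\to K_*$ uniformly on compact sets. Restricting $k-Rk$ to an arbitrarily large ball about $z$, we get $\liminf\|k-Rk\|^2\ge\Delta'$, again uniformly in $u$. We may therefore fix $L$ so that (4.4) holds and

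$$W(u)\ge(1-\varepsilon)(\Lambda+V+\Delta')\qquad\text{for all }u\in L\mathcal I^{d-1}.\tag{4.5}$$

4.3. *The prior.* For large $n$ we can find disjoint open cubes $D_i\subseteq\mathcal R$, where $D_i$ has center $x_i\in\mathcal S$, side $Lh_i$ with $h_i=hb(x_i)$, and last axis along $\nu(x_i)$, such that

$$\sum_im(x_i)(Lh_i)^{d-1}\to(1-\varepsilon)Q_0/\Lambda.\tag{4.6}$$

Indeed, by (2.1) and (2.2), all but an arbitrarily small part of $\mathcal S$ is covered by finitely many disjoint compact pieces in the interior of $\mathcal R$, each a nearly flat graph over a Jordan measurable set, on which $b$ and $m$ are nearly constant. On each piece, place the centers above a lattice whose spacing slightly exceeds the sides of the cubes. By (4.2), this brings the sum in (4.6) as near $Q_0/\Lambda$ as we wish, and we discard the surplus cubes.

Let $\pi_i$ be the similarity of ratio $1/h_i$ that maps $D_i$ onto $(-L/2,L/2)^d$ and takes $\nu(x_i)$ to the last coordinate direction. Fix $T>0$. Let $\theta_i$ be independent standard normal $M$-vectors, conditioned on $|\theta_i|\le T$. Take $f=f_0$ and

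$$\eta_\theta=\eta_0+g,\qquad g=\sum_i\alpha_i\,\theta_i\cdot(\psi\circ\pi_i),\qquad\alpha_i=\{4nf_0(x_i)h_i^d\}^{-1/2}.$$

Since $\alpha_i=O(h^{p/2})$ and $p\ge3$, we have $\|g\|_{C^1}\to0$ uniformly in $\theta$. Also $0\le\eta_\theta\le1$ for large $n$, because $\eta_0=\frac12+o(1)$ on the support of $g$. Scaling gives

$$\mathcal E_s(g)=\sum_im(x_i)h_i^{d-1}\|\nabla^s(\theta_i\cdot\psi)\|^2.$$

The terms are independent and each is $O(h^{d-1})$, so the variance of the sum tends to zero. The covariance matrix of $\theta_i$ is at most $I$, so by (4.4) and (4.6) the mean is at most $(1-\varepsilon^2)Q_0+o(1)$. The support of $g$ has volume $O(h)$, whence $\int\nabla^s\eta_0\cdot\nabla^sg=o(1)$ by the Cauchy–Schwarz inequality. Consequently,

$$\Pr\{(\eta_\theta,f_0)\in\mathcal N(\delta)\}\to1.\tag{4.7}$$

4.4. *Integration across the boundary.* Describe $x\in D_i$ by the first $d-1$ coordinates $u$ of $\pi_i(x)$, together with $t=\{\eta_0(x)-\frac12\}/\alpha_i$. Retain only those points with $u\in L\mathcal I^{d-1}$ and $|t|\le T$. Because $\eta_0\in C^1$ and $\alpha_i=o(h)$, each such pair corresponds to exactly one $x\in D_i$, and uniformly,

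$$\pi_i(x)=(u,o(1)),\qquad dx=\{1+o(1)\}\frac{\alpha_ih_i^{d-1}}{a(x_i)}\,du\,dt,$$

$$\eta_\theta(x)-\tfrac12=\alpha_i\{t+\theta_i\cdot\psi(u,0)+o(1)\}.$$

Note that $w(x_i)\alpha_i^2=h^pc_0^pm(x_i)$. The retained points therefore contribute to the regret the amount

$$h^pc_0^p\sum_im(x_i)h_i^{d-1}\iint\mathcal L_i(u,t)\,du\,dt+o(h^p),\tag{4.8}$$

where $\mathcal L_i$ equals $2\{t+\theta_i\cdot\psi(u,0)\}_+$ if $x$ is labeled 0, and $2\{t+\theta_i\cdot\psi(u,0)\}_-$ if $x$ is labeled 1. The quantity (4.8) is at most $Ch^p$ for all $\theta$ and all classifiers. By (4.7), its expectation over prior and data is thus a lower bound, up to $o(h^p)$, for the supremum in (2.5).

Fix $u$, $t$ and $i$, and condition on $\theta_{i'}$ for all $i'\ne i$. The decision at $x$ is based on $n$ copies of $(U,Y)$, where $U=X$ for Theorem 1 and $U=|X-x|$ for Theorem 3. The law of $U$ does not depend on $\theta_i$, and

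$$\Pr(Y=1\mid U)=\bar\eta(U)+\theta_i\cdot\Psi(U),\qquad\Psi(U)=\alpha_iE\{\psi(\pi_iX)\mid U\},$$

with $\bar\eta$ free of $\theta_i$. Here $\Psi=O(h^{p/2})$, and $\Psi$ vanishes unless $|X-x|\le Ch$, in which case $\bar\eta=\frac12+o(1)$. Continuity of $f_0$ and $\psi$ gives $4nE(\Psi\Psi^{\mathrm T})\to H=H(u)$.

By Taylor expansion and Lindeberg's theorem, the log-likelihood ratio of $\theta_i=\vartheta$ against $\theta_i=0$ is, under the latter,

$$\vartheta\cdot Z_n-\tfrac12\vartheta^{\mathrm T}H\vartheta+o_P(1),$$

uniformly in $|\vartheta|\le T$, where $Z_n$ converges in law to $Z\sim N(0,H)$. The cubic remainder has expectation $O(nh^dh^{3p/2})=o(1)$.

The Bayes risk of a choice between two actions is the null expectation of the smaller of the two likelihood-weighted losses. Fatou's lemma therefore shows that the lower limit of the conditional mean of $\mathcal L_i(u,t)$ is at least

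$$\varrho_T(u,t)=E\min_\pm\int_{|\vartheta|\le T}2\{t+\vartheta\cdot\psi(u,0)\}_\pm\,e^{\vartheta\cdot Z-\vartheta^{\mathrm T}H\vartheta/2}\,\Phi(d\vartheta),$$

where $\Phi$ is the standard normal law on $\mathbb R^M$. This holds along every sequence of choices of $i$, of the other $\theta_{i'}$ and of the classifier, and hence uniformly in them.

As $T\uparrow\infty$, $\varrho_T$ increases to the Bayes risk $\varrho$ in the Gaussian shift experiment with information $H$ and prior $\Phi$. In that experiment the posterior law of $\vartheta\cdot\psi(u,0)$ is normal with variance $W(u)$. Translating $t$ by the posterior mean, and taking $G\sim N(0,W(u))$, we obtain

$$\int_{-\infty}^\infty\varrho(u,t)\,dt=\int_{-\infty}^\infty2E(G-|t|)_+\,dt=W(u).$$

Now apply Fatou's lemma to the expectation of (4.8), use (4.6), let $T\to\infty$, and use (4.5). The lower limit in (2.5) is at least

$$(1-\varepsilon)^{d+1}c_0^pQ_0\,(\Lambda+V+\Delta')/\Lambda.$$

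In view of (4.2), letting $\varepsilon\to0$ proves Theorems 1 and 3. ∎

## 5. Proofs of Theorem 2 and the corollary.

It suffices to show that $\limsup h^{-p}E\operatorname{reg}_{P_n}(\hat A_n)\le\mathsf C(P_0)$ whenever $P_n=(\eta_n,f_n)$ satisfies $\mathcal E_s(\eta_n)\le Q$, $\eta_n\to\eta_0$ in $C^1$ and $f_n\to f_0$ uniformly. Fix such a sequence. Since $0\le\eta_n\le1$, it is bounded in $H^s(\Omega)$.

Call an event *likely* if its probability is $1-O(n^{-2})$. Complements of likely events contribute $o(h^p)$ to expected regret. All terms written $o(1)$ below have uniform nonrandom bounds.

5.1. *The piecewise polynomial fit.* Let $\tilde\eta$ be $\tilde\eta_s$ or $\tilde\eta_s'$, based on $N$ observations. Write $\tilde\eta=\eta_n+\beta+Z$, where $\eta_n+\beta$ is the conditional mean given the design. Let $\Pi$ be the $L^2$ projection onto piecewise polynomials of degree at most $s-1$. Gradients of piecewise smooth functions are taken cube by cube.

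We claim that there is a likely event, determined by the design, on which

$$\|\beta\|_\infty\le C\ell,\qquad\|\beta\|^2+\ell^2\|\nabla\beta\|^2\le C\ell^{2s},\tag{5.1}$$

and on which, conditionally on the design, each $\phi\in L^2(\Omega)$ satisfies

$$\operatorname{var}\Big(\int\phi Z\Big)\le\frac{1+o(1)}{4N}\int\frac{\phi^2}{f_0},\qquad\Pr\Big\{\Big|\int\phi Z\Big|>C\|\Pi\phi\|\Big(\frac{\log n}{N}\Big)^{1/2}\Big\}\le n^{-4}.\tag{5.2}$$

To see this, take an orthonormal polynomial basis on each cube $D$. Its elements are bounded by $C\ell^{-d/2}$. Since $N\ell^d\ge n^c$, Bernstein's inequality makes it likely that every empirical Gram matrix, normalized by $N$, equals $f_0(x_D)I+o(1)$, where $x_D$ is the center of $D$. On that event $\int\phi Z=\sum_l\gamma_l\{Y_l-\eta_n(X_l)\}$, with

$$\sum_l\gamma_l^2=\frac{1+o(1)}{N}\sum_D\frac{1}{f_0(x_D)}\int_D(\Pi\phi)^2.$$

The bound $\eta_n(1-\eta_n)\le\frac14$ and Hoeffding's inequality give (5.2).

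Next put $r=\eta_n-\Pi\eta_n$. The Lipschitz property of $\eta_n$ and the Bramble–Hilbert lemma show that $r$ satisfies the bounds in (5.1). Moreover $\beta=\tilde r-r$, where $\tilde r$ is the least-squares fit to the values $r(X_l)$. On the Gram matrix event,

$$\int_D\tilde r^2\le\frac CN\sum_{X_l\in D}r(X_l)^2,$$

and $D$ contains at most $CN\ell^d$ design points. The variables $r(X_l)^2$ are bounded by $C\ell^2$ and have mean at most $C\ell^{2s}$. As $N\ell^{2s-2}\ge n^c$, Bernstein's inequality makes it likely that their average is $O(\ell^{2s})$. Equivalence of norms on polynomials now gives (5.1).

Applying (5.2) to each basis function shows that it is likely that $\|Z\|_\infty\le C\{\log n/(N\ell^d)\}^{1/2}$. This is $o(\ell)$ because $p\ge3$. Thus it is likely that

$$\|\tilde\eta-\eta_n\|_\infty\le C\ell=o(h).\tag{5.3}$$

5.2. *Regret of a fixed candidate.* Fix an admissible $\mu$, and a polynomial field $v$ with no zero on $\mathcal S$. For a nonzero vector $v$ and a unit vector $\nu$, define

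$$B(v,\nu)=\sup_{\xi\perp\nu}\frac1{2\pi}\int\frac{\{1-\mu_v(\xi+\omega\nu)\}^2}{|\xi+\omega\nu|^{2s}}\,d\omega,$$

and put $\bar B=\sup_{x\in\mathcal S}w(x)B\{v(x),\nu(x)\}$. We shall prove that

$$\limsup h^{-p}E\operatorname{reg}_{P_n}(A_{s,\mu,v})\le Q_0\bar B+\frac14\int_{\mathcal S}\frac{\|K_{v(x)}\|^2}{a(x)}\,d\sigma(x).\tag{5.4}$$

About each $x_0\in\mathcal S$ use orthonormal coordinates $(u,t)$, with $t$ along $\nu(x_0)$. In a small box about $x_0$, the field $v$ has no zero, $\partial_t\eta_0\ge c$, and $\{\eta_n=\frac12\}$ is a graph $t=\gamma_n(u)$ with $\gamma_n\to\gamma_0$ in $C^1$. Finitely many such boxes cover $\mathcal S$. Put

$$\mathcal S_n=\{x:\eta_n(x)=\tfrac12,\ \operatorname{dist}(x,\mathcal R)\le h^{1/2}\}.$$

This set eventually lies in any neighborhood of $\mathcal S$. Since $\mathcal R$ is closed, the graph representation gives $\limsup\int_{\mathcal S_n}\phi\,d\sigma\le\int_{\mathcal S}\phi\,d\sigma$ for continuous $\phi\ge0$.

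*Reduction to the boundary.* Let $g_n$ be $\eta_n$ multiplied by a fixed smooth cutoff that is supported in the interior of $\Omega$ and equals 1 near the closed boxes. Put $k(x,y)=K_{hv(x)}(x-y)$. The $K_v$ are Schwartz functions with integral 1 that depend smoothly on $v$. On the boxes,

$$\hat\eta(x)=\int K_{v(x)}(y)g_n(x-hy)\,dy+\int_\Omega k(x,y)(\beta+Z)(y)\,dy+\text{remainder},\tag{5.5}$$

where the remainder and its gradient are smaller than any power of $h$. The first term has gradient $\nabla\eta_0+o(1)$, because $\int\nabla_xK_{v(x)}(y)\,dy=0$. Under (5.3) the second has gradient $O(\ell/h)$. Hence $\nabla\hat\eta=\nabla\eta_0+o(1)$.

Under (5.3), the candidate can differ from the Bayes rule only where $|\eta_n-\frac12|\le2h$ and $\hat\eta$ is on the wrong side of $\frac12$. Consider a line $u=\text{constant}$ in a box. Both $\hat\eta$ and $\eta_n$ increase along it. If it contains an error in $\mathcal R$, then $x=(u,\gamma_n(u))\in\mathcal S_n$, and the errors lie in an interval with endpoint $x$ whose length is $O(h)$ and is at most

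$$\{1+o(1)\}\,|\hat\eta(x)-\tfrac12|/\partial_t\eta_0(x).$$

The regret along the line is therefore at most $\{1+o(1)\}f_0(\hat\eta-\frac12)^2/\partial_t\eta_0$, evaluated at $x$. Now $du=(\partial_t\eta_n/|\nabla\eta_n|)\,d\sigma$. Summing with a continuous partition of unity, we find that under (5.3),

$$\operatorname{reg}_{P_n}(A_{s,\mu,v})\le\{1+o(1)\}\int_{\mathcal S_n}w\,(\hat\eta-\eta_n)^2\,d\sigma.\tag{5.6}$$

Take the expectation of the integral given the design. By (5.2), the variance of $\hat\eta(x)$ is at most $\{1+o(1)\}h^p\|K_{v(x)}\|^2/\{4f_0(x)\}$. This yields the second term in (5.4). Since $\int|k(x,y)|\,dy\le C$ and $\int_{\mathcal S_n}|k(x,y)|\,d\sigma(x)\le C/h$, the term involving $\beta$ in (5.5) has squared $L^2(\mathcal S_n)$ norm at most $C\|\beta\|^2/h=o(h^p)$. It remains to show that $\mathsf b_n(x)=\int k(x,y)g_n(y)\,dy-g_n(x)$ satisfies

$$\limsup h^{-p}\int_{\mathcal S_n}w\,\mathsf b_n^2\,d\sigma\le Q_0\bar B.\tag{5.7}$$

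*The bias on a curved boundary.* Define a real tensor-valued function $M_v$ and a real function $G_{v,v'}$ through their Fourier transforms,

$$\widehat M_v=\frac{(\mu_v-1)(-i\zeta)^{\otimes s}}{|\zeta|^{2s}},\qquad\widehat G_{v,v'}=\frac{(1-\mu_v)(1-\mu_{v'})}{|\zeta|^{2s}}.$$

Both transforms are smooth, and their derivatives of each order $j$ are $O\{(1+|\zeta|)^{-3/2-j}\}$. A function with such a transform is integrable, is smooth away from the origin, and for each $K>0$ is bounded by

$$\Gamma(y)=C_K|y|^{3/2-d}(1+|y|)^{-K};$$

see Stein (1993), Chapter VI, Section 4. Changing $v$ or $v'$ alters $M_v$ and $G_{v,v'}$ by Schwartz functions that depend continuously on those vectors, so the bounds are locally uniform. For large $K$, the function $\Gamma$ is integrable over hyperplanes, and $\Gamma*\Gamma\le C\Gamma$.

For bounded, compactly supported tensor fields $F$, put

$$\mathcal TF(x)=h^{s-d}\int M_{v(x)}\{(x-y)/h\}\cdot F(y)\,dy.$$

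We claim that

$$\int_{\mathcal S_n}w\,(\mathcal TF)^2\,d\sigma\le\{\bar B+o(1)\}\,h^p\|F\|^2.\tag{5.8}$$

By duality and Fubini's theorem, it is enough to bound by $\{\bar B+o(1)\}h^p$ the quadratic form on $L^2(\mathcal S_n)$ with kernel

$$h^{2s-d}\{w(x)w(x')\}^{1/2}\,G_{v(x),v(x')}\{(x-x')/h\}.\tag{5.9}$$

First consider functions supported in a box about $x_0$, and let $v_0=v(x_0)$. The Fourier transform of $u\mapsto G_{v_0,v_0}(u,0)$ is $(2\pi)^{-1}$ times the integral of $\widehat G_{v_0,v_0}$ in the normal direction. Hence convolution on $\mathbb R^{d-1}$ with $h^{2s-d}G_{v_0,v_0}(u/h,0)$ has norm $h^pB\{v_0,\nu(x_0)\}$.

Given $\tau>0$, shrink the box so that $|v-v_0|\le\tau$ and, for large $n$, $|\nabla\gamma_n|\le\tau$. By Schur's test, replacing the flat kernel by $h^{2s-d}G_{v(x),v(x')}\{(x-x')/h\}$ changes the norm by at most

$$h^p\int_{\mathbb R^{d-1}}\sup\big|G_{v,v'}(u,t)-G_{v_0,v_0}(u,0)\big|\,du,$$

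the supremum being over $|t|\le\tau|u|$ and $|v-v_0|,|v'-v_0|\le\tau$. The integral tends to zero with $\tau$, by dominated convergence. In a small box $w$ is near $w(x_0)$ and the surface element is near 1. So, for any $\varepsilon>0$, finitely many boxes cover $\mathcal S$, on each of which the form is bounded by $(\bar B+\varepsilon)h^p$ for large $n$.

Choose smooth $\chi_j$ supported in these boxes, with $\sum\chi_j^2=1$ near $\mathcal S$. Multiplying (5.9) by $\sum_j\chi_j(x)\chi_j(x')$ produces a form bounded by $(\bar B+\varepsilon)h^p$. Moreover,

$$1-\sum_j\chi_j(x)\chi_j(x')=\tfrac12\sum_j\{\chi_j(x)-\chi_j(x')\}^2\le C|x-x'|^2,$$

so by Schur's test the remaining form has norm $O(h^{p+2})$. This proves (5.8).

For smooth, compactly supported $g$, Fourier inversion gives $\int k(x,y)g(y)\,dy-g(x)=\mathcal T(\nabla^sg)(x)$. Let $\mathcal U$ be a small fixed neighborhood of $\mathcal S$. By the decay of $\Gamma$, the part of $\nabla^sg$ outside $\mathcal U$ contributes $O(h^{p}\|\nabla^sg\|)$ to this function on $\mathcal S_n$. Apply (5.8) to the other part, and let $g$ run through mollifications of $g_n$, which converge uniformly and in $H^s$. We obtain

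$$\int_{\mathcal S_n}w\,\mathsf b_n^2\,d\sigma\le h^p\Big\{\bar B\int_{\mathcal U}|\nabla^s\eta_n|^2+o(1)\Big\}.$$

Finally, $\nabla^s\eta_n\to\nabla^s\eta_0$ weakly in $L^2$, so

$$\limsup\int_{\mathcal U}|\nabla^s\eta_n|^2\le Q-\int_{\Omega\setminus\mathcal U}|\nabla^s\eta_0|^2.$$

The right-hand side tends to $Q_0$ as $\mathcal U$ shrinks to $\mathcal S$. This proves (5.7), and hence (5.4).

5.3. *The best candidate.* We first verify that (2.7) is possible. By the definition of $\lambda$, we have $\langle(1-\mu_*)^2/q\rangle\le1$ for all $\xi$. Let $\chi$ be a smooth radial cutoff, with values in $[0,1]$ and equal to 1 near the origin. Let $\tilde\mu\in C_c^\infty$ have the symmetries of $\mu_*$ and approximate it uniformly and in $L^2$. Then $\mu=\chi+(1-\chi)\tilde\mu$ is admissible, and

$$\langle(1-\mu)^2/q\rangle^{1/2}\le1+\|\tilde\mu-\mu_*\|_\infty\sup_\xi\langle(1-\chi)^2/q\rangle^{1/2}.$$

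The last supremum is finite. Taking first the support of $\chi$ small, and then $\tilde\mu$ close to $\mu_*$, gives (2.7).

The quantity $B(v,\nu)$ is the supremum of the Fourier transform of $G_{v,v}$ restricted to $\nu^\perp$. By dominated convergence it is continuous in $(v,\nu)$, and $\|K_v\|$ is continuous too. Also, for $t>0$,

$$B(t\nu,\nu)=t^p\sup_\xi\langle(1-\mu)^2/q\rangle,\qquad\|K_{t\nu}\|^2=(2\pi t)^{-d}\int\mu^2.$$

For any $c>0$, the field $cw^{-1/p}\nu$ is a uniform limit on $\mathcal S$ of polynomial fields with rational coefficients. The infimum of the right-hand side of (5.4) over the enumerated pairs is therefore at most

$$\inf_{c>0}\Big(c^pQ_0+\frac{VJ}{4c^d}\Big)\le\mathsf C(P_0).\tag{5.10}$$

Here we use (4.2) if $Q_0>0$, and let $c\to\infty$ if $Q_0=0$.

5.4. *Selection.* It is likely that $\hat f/f_n=1+o(1)$, by Bernstein's inequality. Condition on a training sample for which this holds. For a candidate $A$ put $\phi=\hat f\,(I_{A^*}-I_A)I_{\mathcal R}$. With $\beta$ and $Z$ now referring to the validation sample,

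$$\operatorname{Crit}_s(A)-\operatorname{Crit}_s(A^*)=\{1+o(1)\}\operatorname{reg}(A)+2\int\phi\,(\beta+Z).\tag{5.11}$$

For large $n$, on each cube $D$ of side $\ell$ that meets $\mathcal R$, either $|\eta_n-\frac12|\ge c$ throughout, or $|\partial_j\eta_n|\ge c$ throughout for some $j$. Slice $D$ into segments in direction $j$, taking $j=1$ in the first case. In either case a subset of a segment with measure $l$ carries $\int|\eta_n-\frac12|\ge cl^2/4$. On such a segment, any $C^1$ function $g$ satisfies

$$\sup g^2\le2\ell^{-1}\int g^2+2\ell\int(\partial_jg)^2.$$

The integral of $|\phi g|$ along a segment is at most $Cl\sup|g|$, where $l$ is the measure of the set on which $\phi\ne0$. The Cauchy–Schwarz inequality, applied over segments and cubes, now gives

$$\Big|\int\phi g\Big|\le C\operatorname{reg}(A)^{1/2}\big(\ell^{-1}\|g\|^2+\ell\|\nabla g\|^2\big)^{1/2}\tag{5.12}$$

for piecewise $C^1$ functions $g$. Taking $g=\Pi\phi$ shows that $\|\Pi\phi\|^2\le C\operatorname{reg}(A)/\ell$.

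Use (5.1) and (5.12) for $\beta$, and (5.2) for $Z$. It is then likely that, simultaneously for all $O(\log^2n)$ candidates,

$$\Big|\int\phi\,(\beta+Z)\Big|\le C\operatorname{reg}(A)^{1/2}\Big(\ell^p+\frac{\log^2n}{n\ell}\Big)^{1/2}\le\frac{C\{t_s\operatorname{reg}(A)\}^{1/2}}{\log n}.$$

The last step uses $p\ge3$, the identity $(nh)^{-1}=h^{p+d-1}$, and $d\ge2$. Thus (5.11) becomes

$$\operatorname{Crit}_s(A)-\operatorname{Crit}_s(A^*)=\{1+o(1)\}\operatorname{reg}(A)+o(t_s).\tag{5.13}$$

The sequence $\eta_n$ is bounded in $H^{s'}$ for $2\le s'\le s$, so (5.13) also holds with any such $s'$ in place of $s$.

Whatever happens at earlier stages, (5.13) shows that the incumbent after stage $s$ has regret at most $\{1+o(1)\}\min_A\operatorname{reg}(A)+2t_s$. At a later stage $s'<s$, the incumbent is replaced only if the criterion falls by at least $t_{s'}$. By (5.13), such a replacement multiplies regret by at most $1+o(1)$. There are $s-2$ later stages, and so

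$$E\operatorname{reg}_{P_n}(\hat A_n)\le\{1+o(1)\}\,E\operatorname{reg}_{P_n}(A_{s,\mu,v})+o(h^p)$$

for every fixed enumerated pair $(\mu,v)$. With (5.4) and (5.10), this proves Theorem 2. ∎

5.5. *Proof of the corollary.* Since $s>1+d/2$, the embedding of $H^s(\Omega)$ in $C^1(\Omega)$ is compact. The energy is lower semicontinuous, so $\mathcal P$ is compact in $C^1\times C$. Its members are regular by (2.6). Applying Theorem 2 along convergent subsequences of nearly worst distributions gives the upper bound.

For the lower bound it suffices to consider $(\eta,f)\in\mathcal P$ with $\mathcal E_s(\eta)<Q$. Put $y=\eta-\frac12$ and

$$\eta_\varepsilon=\eta+\varepsilon y(\tfrac14-y^2).$$

For small $\varepsilon>0$, this function takes values in $[0,1]$ and satisfies (2.6) with strict inequalities. It has the same decision boundary as $\eta$, and its gradient there is $(1+\varepsilon/4)\nabla\eta$. As $H^s(\Omega)$ is an algebra, $\mathcal E_s(\eta_\varepsilon)\to\mathcal E_s(\eta)$. Hence $\mathsf C(\eta_\varepsilon,f)\to\mathsf C(\eta,f)$.

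For small $\delta$, the class $\mathcal P$ contains every member of the neighborhood $\mathcal N(\delta)$ of $(\eta_\varepsilon,f)$ that has design density $f$. Apply Theorem 1, let $\varepsilon\to0$, and take the supremum over $(\eta,f)$. ∎

## References

Audibert, J.-Y. and Tsybakov, A. B. (2007). Fast learning rates for plug-in classifiers. *Ann. Statist.* **35** 608–633.

Binev, P., Cohen, A., Dahmen, W. and DeVore, R. (2014). Classification algorithms using adaptive partitioning. *Ann. Statist.* **42** 2141–2163.

Cannings, T. I., Berrett, T. B. and Samworth, R. J. (2020). Local nearest neighbour classification with applications to semi-supervised learning. *Ann. Statist.* **48** 1789–1814.

Donoho, D. L. (1994). Statistical estimation and optimal recovery. *Ann. Statist.* **22** 238–270.

Efromovich, S. (1996). On nonparametric regression for IID observations in a general setting. *Ann. Statist.* **24**.

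Efromovich, S. and Pinsker, M. S. (1984). A learning algorithm for nonparametric filtering. *Automat. Remote Control* **45** 1434–1440.

Golubev, G. K. (1991). LAN in problems of nonparametric estimation of functions and lower bounds for quadratic risks. *Theory Probab. Appl.* **36** 152–157.

Hall, P. and Kang, K.-H. (2005). Bandwidth choice for nonparametric classification. *Ann. Statist.* **33** 284–306.

Hall, P., Park, B. U. and Samworth, R. J. (2008). Choice of neighbor order in nearest-neighbor classification. *Ann. Statist.* **36** 2135–2152.

Lepski, O. V. (1990). On a problem of adaptive estimation in Gaussian white noise. *Theory Probab. Appl.* **35** 454–466.

Li, K.-C. (1982). Minimaxity of the method of regularization on stochastic processes. *Ann. Statist.* **10** 937–942.

Mammen, E. and Tsybakov, A. B. (1999). Smooth discrimination analysis. *Ann. Statist.* **27** 1808–1829.

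Marron, J. S. (1983). Optimal rates of convergence to Bayes risk in nonparametric discrimination. *Ann. Statist.* **11** 1142–1155.

Pinsker, M. S. (1980). Optimal filtering of square-integrable signals in Gaussian noise. *Problems Inform. Transmission* **16** 120–133.

Samworth, R. J. (2012). Optimal weighted nearest neighbour classifiers. *Ann. Statist.* **40** 2733–2763.

Stein, E. M. (1993). *Harmonic Analysis.* Princeton Univ. Press.

Xu, Z., Ghosh, S. and Tan, Y. S. (2026). On the statistical optimality of optimal decision trees. arXiv:2603.05340.

Yang, Y. (1999). Minimax nonparametric classification. I. Rates of convergence. *IEEE Trans. Inform. Theory* **45** 2271–2284.
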